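\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Leb}{Leb}

\title[Random transport and the Brownian Castle]{On the convergence of the random transport equation to the Brownian Castle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Brownian Castle is a scale invariant random interface introduced by Cannizzaro and Hairer \cite{ch}. They obtained it as the limit of ballistic deposition at infinite temperature, and conjectured that it also governs the transport equation $\partial_th=\eta\,\partial_xh+\mu$ driven by stationary mixing fields. We prove this conjecture for smooth fields that have all moments and mix faster than any power, under the necessary condition that the characteristics have positive effective diffusivity. The fields need not be small, Gaussian, Markovian or independent of each other, although correlation between them may tilt the limit. The main step is to show that the characteristics, which never meet, approach each other exponentially fast.
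\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the large scale behavior of the solution of
\begin{equation}\label{pde}
\partial_th=\eta\,\partial_xh+\mu,\qquad t\ge0,\ x\in\R,
\end{equation}
where $\eta$ and $\mu$ are space-time stationary random fields. The first field moves the graph of $h$ sideways, the second moves it up and down, and nothing smooths it. Cannizzaro and Hairer \cite{ch} proposed \eqref{pde} as the model equation for a universality class distinct from the Edwards--Wilkinson and KPZ classes. Its fixed point, the Brownian Castle, is a Brownian motion indexed by a forest of coalescing Brownian paths. They proved convergence to it for a lattice model whose heights are read off independent random walks that coalesce on meeting. In \cite[Section 1.3]{ch} they conjectured that, for sufficiently mixing fields, the solution of \eqref{pde} converges in a weak sense to the Brownian Castle under the $1:1:2$ scaling.

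The closest earlier results that we know deal with the positions of characteristics. Convergence to coalescing Brownian motions was proved by Piterbarg \cite{pi} for isotropic Brownian flows and by Norris and Turner \cite{nt} for disturbance flows; see also \cite{clpz}. These flows have independent increments in time. For velocities correlated in time, a single trajectory was studied in \cite{kp} for incompressible Gaussian fields and in \cite{kk} for compressible ones. Monotonicity was used in \cite{bht} to obtain a law of large numbers for one-dimensional walks under non-uniform mixing.

Convergence of positions is not enough for \eqref{pde}. Distinct characteristics never meet. If two of them stayed at a distance of order one, they would look coalesced on the diffusive scale and yet collect different values of $\mu$.

Here we prove the conjecture (Theorem \ref{main}), with two qualifications that cannot be avoided. The effective diffusivity of the characteristics has to be positive, which mixing alone does not guarantee, and a linear tilt may appear when $\eta$ and $\mu$ are correlated. We check positivity for Gaussian and Poisson moving averages. We also prove that positive diffusivity forces a negative Lyapunov exponent and exponential synchronization (Theorem \ref{sync}). Finally, we show that the Skorohod convergence obtained in \cite{ch} for the lattice model can fail for \eqref{pde}.

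Our scheme is taken from the work of Santos, Valle and Zuazn\'abar \cite{svz} on the drainage network with branching, which builds on \cite{ss,cfd,cv} and was completed in \cite{rs}. There, paths are confined between left and right paths with small opposite drifts. They are treated as independent down to a mesoscopic distance, and what happens below that distance is controlled by a coalescence time estimate. Equation \eqref{pde} has no branching, but we treat dependence in time as if it were branching. At regular intervals we ignore the field for a short while and allow the characteristic to go anywhere within its reach. The leftmost and rightmost continuations then see a fresh environment.

Two further arguments take the place of exact coalescence. One is a finite-time form of the relation between entropy and Lyapunov exponents, which goes back to Ledrappier \cite{le}, Baxendale \cite{ba} and Crauel \cite{cr}; see \cite{ma} for its use in synchronization on the circle. The other is the selection of a time after which a trajectory contracts uniformly, an idea of Pliss \cite{pl}.

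Section \ref{s:bc} recalls the Brownian Castle. Section \ref{s:model} describes the model, states the results and introduces the left and right paths. Section \ref{s:sync} contains the synchronization estimates, and Sections \ref{s:fdd} and \ref{s:proof} prove the convergence. Auxiliary proofs and the discussion of non-degeneracy are in the appendices.

\section{The Brownian Castle}\label{s:bc}

Fix distinct points $(t_i,x_i)\in(0,\infty)\times\R$, $1\le i\le q$, and put $T=\max_it_i$. The paths below run backward from time $T$, so the $i$-th path starts when their clock shows $T-t_i$.

Let $\Sigma$ be a $2\times2$ covariance matrix with $\Sigma_{11}>0$. Take independent planar Brownian motions with covariance $\Sigma$, the $i$-th one starting from $(x_i,0)$ at time $T-t_i$. Path $i$ is \emph{free}, and follows its own Brownian motion, until its first coordinate meets that of a free path $j<i$. It is then \emph{absorbed}, and from that time on both of its coordinates copy the increments of path $j$. We call the resulting family $(B^i,W^i)_{i\le q}$ the \emph{$\Sigma$-coalescing system}.

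\begin{definition}
Let $\sigma>0$ and $\tau\ge0$. The Brownian Castle with coefficients $(\sigma,\tau)$ started from $h_0$ is the random field whose values at the points $(t_i,x_i)$ are distributed as $(h_0(B^i_T)+W^i_T)_{i\le q}$, with $\Sigma=\mathrm{diag}(\sigma^2,\tau^2)$.
\end{definition}

For $\sigma=\tau=1$ this is the definition in \cite[Section 1.1]{ch}. Other positive values amount to a change of units.

\begin{lemma}\label{tilt}
For general $\Sigma$, put $\sigma^2=\Sigma_{11}$, $\theta=\Sigma_{12}/\sigma^2$ and $\tau^2=\Sigma_{22}-\theta^2\sigma^2$. Then $(h_0(B^i_T)+W^i_T+\theta x_i)_{i\le q}$ is distributed as the values at $(t_i,x_i)$ of the Brownian Castle with coefficients $(\sigma,\tau)$ started from $x\mapsto h_0(x)+\theta x$.
\end{lemma}

\begin{proof}
The family $(B^i,W^i-\theta(B^i-x_i))_{i\le q}$ is the $\mathrm{diag}(\sigma^2,\tau^2)$-coalescing system.
\end{proof}

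\section{The random transport equation}\label{s:model}

\subsection{Model description and main results}

The following two conditions are assumed throughout.

\smallskip
\noindent\textbf{Condition (A1)}: The law of $(\eta,\mu)$ is invariant under the translations of $\R^2$. The fields $\eta,\partial_x\eta,\partial_x^2\eta,\mu,\partial_x\mu$ are continuous, and their supremum norms on the unit square have finite moments of all orders.

\smallskip
\noindent\textbf{Condition (A2)}: For all $\epsilon,p>0$ there is $C$ such that, for every $N\ge1$,
$$|P(E\cap E')-P(E)P(E')|\le CN^{-p}$$
whenever $E$ depends on $(\eta,\mu)$ in a set of diameter at most $N$, and $E'$ depends on $(\eta,\mu)$ in a half-plane at distance at least $N^\epsilon$ from that set.

\smallskip
Condition (A2) holds in particular when the range of dependence is finite.

Since the solution is found by following characteristics backward, we set $V(t,x)=\eta(-t,x)$ and $U(t,x)=\mu(-t,x)$. Let $\Phi_{s,t}$ be the flow
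$$\partial_t\Phi_{s,t}(x)=V(t,\Phi_{s,t}(x)),\qquad\Phi_{s,s}(x)=x.$$
By (A1), $V$ grows sublinearly, so the $\Phi_{s,t}$ are increasing diffeomorphisms of $\R$. The solution of \eqref{pde} is
\begin{equation}\label{sol}
h(t,x)=h(0,\Phi_{-t,0}(x))+\int_{-t}^0U(s,\Phi_{-t,s}(x))\,ds,
\end{equation}
and we take this as the definition when $h(0,\cdot)$ is not smooth. Write
$$X_t=\Phi_{0,t}(0),\qquad D^r_t=\Phi_{0,t}(r)-\Phi_{0,t}(0),$$
$$A_t=\int_0^tU(s,X_s)\,ds,\qquad S_t=\log\Phi_{0,t}'(0)=\int_0^t\partial_xV(s,X_s)\,ds.$$

\begin{proposition}\label{const}
There are $v\in\R$, $\sigma\ge0$ and $c>0$ such that $EX_t=vt+O(t^{1/2-c})$ and $\Var X_t=\sigma^2t+O(t^{1-c})$ as $t\to\infty$.
\end{proposition}

Given a c\`adl\`ag function $h_0$, let $h_n$ be the solution with $h_n(0,x)=nh_0(x/n)$.

\begin{theorem}\label{main}
Suppose that $\sigma>0$. There are constants $a,\theta\in\R$ and $\tau\ge0$, depending only on the law of $(\eta,\mu)$, with the following property. Put
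$$H_n(t,x)=\frac1n\Big(h_n(n^2t,\,nx-vn^2t)-an^2t\Big).$$
Then $H_n(t,x)+\theta x$ converges in finite-dimensional distributions to the Brownian Castle with coefficients $(\sigma,\tau)$ started from $h_0(x)+\theta x$. If $h_0$ is bounded, the convergence also holds in law in $L^1_{\rm loc}([0,\infty)\times\R)$. If $\eta$ and $\mu$ are independent, then $\theta=0$ and $a=E\mu(0,0)$.
\end{theorem}

\begin{theorem}\label{sync}
Suppose that $\sigma>0$. Then $S_t/t$ converges almost surely to a constant $\lambda<0$. Moreover, there is $\delta>0$ such that for all $\zeta>0$, $r\ge0$ and $t\ge1$,
$$P\big(D^r_s>e^{\lambda s/4}\text{ for some }s\ge t\big)\le C_\zeta\big(r\,t^{\zeta-1/2}+t^{-\delta}\big).$$
\end{theorem}

The next result, proved in Appendix \ref{a:sigma}, gives concrete fields for which both coefficients of the limit are positive.

\begin{proposition}\label{examples}
Let $\eta=\varphi*\xi$ with $\varphi\in C_c^\infty(\R^2)$ and $\int\varphi\ne0$. Suppose that $\xi$ is Gaussian white noise, or that $\xi$ is a homogeneous Poisson process and $\varphi\ge0$. Then $\sigma>0$. If moreover $\mu$ is independent of $\eta$, and its covariance function is non-negative and not identically zero, then $\tau>0$.
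\end{proposition}

\begin{remark}
The hypothesis $\sigma>0$ is necessary. If $\sigma=0$, the rescaled foot of the characteristic through $(t,x)$ converges to $x$. For continuous $h_0$, any limit law of $H_n(t,x)$ then depends on $h_0$ only through $h_0(x)$, unlike that of a Brownian Castle. This case occurs for non-constant fields of finite range. Indeed, let $\psi$ be a smooth stationary field of finite range, with bounded derivatives, $|\psi|\le1$ and $|\partial_x\psi|\le1/2$. For $V=-\partial_t\psi/(1+\partial_x\psi)$ the quantity $X_t+\psi(t,X_t)$ is constant, so $|X_t|\le2$.

The tilt cannot be omitted either: $\mu=\eta$ gives $A=X$ and $\theta=1$.
\end{remark}

\begin{remark}
Theorem \ref{main} does not extend to the Skorohod topology in $x$. Take $\mu=\partial_x\eta$ and $h_0=0$, so that $h_n(t,x)=\log\Phi'_{-t,0}(x)$ and $a=\lambda$. By Proposition \ref{fdd} below, with probability bounded away from zero the flow maps a given interval of length $n$ to a longer one in time $n^2$. On that event the mean value theorem gives $\sup_{x\in[0,1]}H_n(1,x)\ge|\lambda|n$.
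\end{remark}

\subsection{Restarting in a fresh environment}

We fix some conventions. The letter $N$ denotes a large parameter. A quantity is \emph{negligible} if it is $O(N^{-p})$ for every $p$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $Y\prec y$ if, for every $\zeta>0$, $|Y|\le N^\zeta y$ w.o.p. These bounds are uniform in auxiliary parameters, so polynomially many of them can be combined. In a statement such as $X_t\prec t$, the role of $N$ is played by $t$.

Let $K(R)$ be one plus the largest supremum norm on $[-R,R]^2$ of the five fields in (A1). A union bound gives $K(R)\prec1$. If a characteristic from the origin leaves $[-R,R]$ within time $\sqrt R$, then $K(R)\ge\sqrt R$. Hence, over times of order $N$, displacements and integrals of $U$ and $\partial_xV$ along characteristics have $L^p$ norms $O(N^3)$ for every $p$. For such variables, events of negligible probability can be dropped from expectations. Also, for $y\ge1$, the relation $Y\prec y$ is equivalent to $\|Y\|_p\le C_{p,\zeta}N^\zeta y$ for all $p,\zeta$. By stationarity,
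\begin{equation}\label{mean}
ED^r_t=r,
\end{equation}
and the same is true for the inverse flow.

Put
$$K=K(N^3),\qquad g=N^\epsilon,\qquad w=N^{2\epsilon},$$
where $\epsilon=1/100$ unless a smaller value is specified. W.o.p.\ $K\le g/4$, and then none of the characteristics considered below moves more than $w/2$ in time $2g$.

Let $\F_t$ and $\G_t$ be generated by $(V,U)$ at times $\le t$ and $\ge t$ respectively. If $Y$ is a function of the field, $Y[t,z]$ denotes its value on the field seen from the point $(t,z)$. A \emph{block variable} of duration $\ell\le N$ and width $b\in[3g,3N^2]$ is a random vector of fixed dimension such that:
\begin{itemize}
\item it is a function of the field at times in $[0,\ell]$, with $L^p$ norms $O(N^3)$;
\item it agrees w.o.p.\ with a function of the field in $[0,\ell]\times[-b/3,b/3]$.
\end{itemize}
Variables built from characteristics started in $[-3N,3N]$ have width $3N^2$. We mention the width only when a smaller one is needed.

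\begin{lemma}\label{fresh}
Let $Y$ be a block variable of width $b$ with coordinates in $N^{-1}\Z$. Fix $q$, and let $Z^1,\dots,Z^q$ be $\F_t$-measurable integers, bounded by $N^2$ w.o.p. Consider the total variation distance between the conditional law of $(Y[t+g,Z^i])_{i\le q}$ given $\F_t$ and the law of $q$ independent copies of $Y$. Its expectation on the event $\{|Z^i-Z^j|>b\text{ for all }i\ne j\}$ is negligible.
\end{lemma}

The proof is in Appendix \ref{a:aux}. We apply the lemma to real variables after rounding them down to $N^{-1}\Z$. This changes each of our sums by $O(1)$, and we will not mention it again. Two consequences are used repeatedly.

\smallskip
\noindent\emph{Restarting a pair.} Let $\Delta_t$ be the distance between two characteristics started in $[0,s]\times[-N,N]$, where $s\le N$. Let $E\in\F_s$ be an event on which $\Delta_s\le u\le N$, and let $Z$ be the integer part of the lower position at time $s$. On $E$, w.o.p.\ both characteristics lie in $[Z-w,Z+u+w]$ at time $s+g$. Since the flow is monotone, every increasing set $\mathcal A$ of functions on $[0,N]$ satisfies
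\begin{equation}\label{restart}
P(E,\ \Delta_{s+g+\cdot}\in\mathcal A)\le P(E)\,P(D^{u+2w}_{\cdot}\in\mathcal A)+\text{negligible}.
\end{equation}

\noindent\emph{Blocks along a characteristic.} Let $T_k=T_0+kL$, with $T_0\ge0$, $L\ge3g$ and $T_m\le N$. For a block variable $Y$ of duration $L-g$, put
$$Z_k=\lfloor X_{T_k}\rfloor,\qquad Y_k=Y[T_k+g,Z_k],\qquad0\le k<m.$$
The variable $Y_k$ is $\F_{T_{k+1}}$-measurable. By Lemma \ref{fresh}, the sequence $(Y_k)$ can therefore be coupled w.o.p.\ with independent copies of $Y$. In particular, for $y\ge1$, the Marcinkiewicz--Zygmund inequality shows that
\begin{equation}\label{sum}
Y-EY\prec y\quad\text{implies}\quad\sum_{k<m}(Y_k-EY)\prec\sqrt m\,y.
\end{equation}

\subsection{Left and right paths}

The position $X_{T_k+g}$ may be correlated with the field that follows it. We therefore compare the true increment over a block with the increment along the characteristic from $(T_k+g,Z_k)$.

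\begin{definition}
We call $F\in\{X,A\}$ \emph{tame} if there is $\delta>0$ such that, for all blocks as above with $L\ge N^{3/4}$, some block variable $\Omega\ge0$ of duration $L-g$ satisfies:
\begin{enumerate}
\item[(T1)] w.o.p., $|F_{T_{k+1}}-F_{T_k}-(F_{L-g})_k|\le\Omega_k$ for all $k<m$;
\item[(T2)] if $\gamma\ge1/2$ and $F_t-EF_t\prec t^\gamma$, then $\Omega\prec L^\gamma$;
\item[(T3)] $P(\Omega>N^{1/8})\le CN^{-\delta}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{tame}
Let $F$ and $F'$ be tame. Then $F_t-EF_t\prec\sqrt t$. Moreover, there are $c\in(0,1/4]$ and constants $a_F,\Sigma_{FF'}$ such that
$$\|\Omega\|_2\le CN^{1/2-c},\qquad EF_t=a_Ft+O(t^{1/2-c}),$$
$$\Cov(F_t,F'_t)=\Sigma_{FF'}\,t+O(t^{1-c}).$$
\end{lemma}

This lemma is also proved in Appendix \ref{a:aux}.

\begin{proof}[Proof of Proposition \ref{const}]
We check that $X$ is tame. W.o.p., on $[T_k+g,T_{k+1}]$ the characteristic lies between the \emph{left path} from $(T_k+g,Z_k-w)$ and the \emph{right path} from $(T_k+g,Z_k+w)$. So (T1) holds with
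$$\Omega=1+\Phi_{0,L-g}(w)-\Phi_{0,L-g}(-w).$$
Both variables $\Phi_{0,L-g}(\pm w)\mp w$ have the law of $X_{L-g}$, which gives (T2). By \eqref{mean}, $E\Omega=1+2w$, and Markov's inequality gives (T3).
\end{proof}

Replacing $V(t,x)$ by $V(t,x+vt)-v$ and $U(t,x)$ by $U(t,x+vt)$ preserves (A1), (A2), $A$, $S$, $D$ and $\sigma$. It also removes the moving frame from $H_n$. \emph{In Sections \ref{s:sync}--\ref{s:proof} we assume that $v=0$ and $\sigma>0$.} Then
\begin{equation}\label{width}
\sup_{t\le L}|X_t|\prec\sqrt L\qquad\text{for }N^{3/4}\le L\le N.
\end{equation}
To see this, use Lemma \ref{tame} at integer times larger than $N^{1/4}$, and the speed bound $K\prec1$ at the remaining times.

\section{Estimates for synchronization times}\label{s:sync}

In this section we prove Theorem \ref{sync}. We first bring two characteristics to a mesoscopic distance, then to a distance smaller than one, and finally to an exponentially small distance.

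\subsection{Polynomial estimates}

\begin{lemma}\label{meso}
For all $t\ge1$, $r\ge0$ and $u>0$,
$$P(D^r_t>u)\le C\big(rt^{-1/2}+t^{-1/10}+t^{2/5}/u\big).$$
\end{lemma}

\begin{proof}
Take $N=t$. We may assume that $N$ is large and $r\le\sqrt N$. Let $m=\lfloor N^{1/4}\rfloor$, $L=N/m$, $T_0=0$ and $b=N^{2/5}$. Put $Z'_k=\lfloor\Phi_{0,T_k}(r)\rfloor$, and let $\nu$ be the first $k$ with $Z'_k-Z_k\le b$. Apply \eqref{restart} on each event $\{\nu=k\}$, $k<m$, and use \eqref{mean}. This gives
$$P(\nu<m,\ D^r_N>u)\le(b+1+2w)/u+\text{negligible}.$$

For $k<\nu$, bound the upper characteristic by its right path and the lower one by its left path. By \eqref{width}, the displacements of these paths are block variables of width $b$. Lemma \ref{fresh} then gives a coupling with a random walk $(R_k)$ such that w.o.p.
$$0\le D^r_{T_k}\le r+R_k+3wk\qquad\text{for }k\le\nu\wedge m.$$
Each step of $R$ is the difference of two independent copies of $X_{L-g}$. Since $3wm\le b$, on $\{\nu\ge m\}$ the walk stays in $[-r-b,\infty)$ up to step $m$.

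The steps are symmetric, and w.o.p.\ bounded by $b$. If $R_m<-r-2b$, the walk has left $[-r-b,\infty)$ and ends strictly below its exit position. Given an exit, this has probability at most $1/2$. Hence
$$P(\nu\ge m)\le P(|R_m|\le r+2b)+\text{negligible}.$$
Now $\Var R_m\sim2\sigma^2N$, and the steps are $\prec\sqrt L$. By the Berry--Esseen theorem, the last probability is at most $C(r+b)N^{-1/2}+CN^{-1/10}$.
\end{proof}

\begin{lemma}\label{micro}
There is $\delta_0\in(0,1/2)$ such that, for all $t\ge1$ and $r\ge0$,
$$E(D^r_t\wedge1)\le C\big(rt^{-1/2}+t^{-\delta_0}\big).$$
\end{lemma}

\begin{proof}
Let $M=\lceil t^{9/20}\rceil$. The variable $D^M_t$ is a sum of $M$ non-negative variables distributed as $D^1_t$. By Lemma \ref{meso} with $u=t^{17/40}$,
$$M\,E(D^1_t\wedge1)\le E(D^M_t\wedge M)\le u+M\,P(D^M_t>u)\le CMt^{-1/40}.$$
Since $x\mapsto x\wedge1$ is subadditive, it follows that
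\begin{equation}\label{crude}
E(D^r_t\wedge1)\le C(r+1)t^{-1/40}.
\end{equation}

To improve the dependence on $r$, we reduce the distance in finitely many stages. Fix $J$ with $(19/20)^J\le1/80$, and put
$$\ell_j=(t/4)^{(19/20)^j},\qquad u_j=\ell_j^{9/20},\qquad0\le j\le J.$$
Take $N=t$ large, and $\epsilon$ so small that $w\le u_J$. Let $s_0=\ell_0$ and $s_{j+1}=s_j+g+\ell_{j+1}$, so that $s_J+g\le t/2$. Lemma \ref{meso} gives
$$P(D^r_{s_0}>u_0)\le C(rt^{-1/2}+t^{-1/20}).$$
Together with \eqref{restart}, it also gives, for $j<J$,
$$P(D^r_{s_j}\le u_j,\ D^r_{s_{j+1}}>u_{j+1})\le C\big(u_j\ell_{j+1}^{-1/2}+\ell_{j+1}^{-1/20}\big)\le C\ell_J^{-1/40}.$$
Finally, \eqref{restart} and \eqref{crude} yield $E[D^r_t\wedge1;\,D^r_{s_J}\le u_J]\le Ct^{-1/80}$. Adding these bounds proves the lemma.
\end{proof}

We record how this controls the distortion of the flow. Put $I^r_t=\int_0^t(D^r_s\wedge1)\,ds$. For $1\le t\le N$ and $r\le N$,
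\begin{equation}\label{dist}
EI^r_t\le C(r\sqrt t+t^{1-\delta_0}),\qquad\sup_{x\in[0,r]}|\log\Phi'_{0,t}(x)-S_t|\le2KI^r_t\quad\text{w.o.p.}
\end{equation}
The second bound holds simultaneously for all such $t$, because $|\partial_xV(s,x)-\partial_xV(s,y)|\le2K(|x-y|\wedge1)$ in the box defining $K$.

\subsection{The Lyapunov exponent}

The contraction in Lemma \ref{micro} cannot simply be iterated, since each restart widens the interval by $2w$. We add up entropy instead.

\begin{lemma}\label{entropy}
For every $\beta>0$ and all large $N$, $ES_N\le-N^{1-\beta}$.
\end{lemma}

\begin{proof}
Call a field \emph{stationary} if it has the form $\psi(y)=Y[0,y]$, and write $E\psi$ for $E\psi(0)$. If $\psi\ge0$ is stationary, so is the density $(\Phi_{s,t})_*\psi$ of the image of $\psi(x)\,dx$, and
\begin{equation}\label{mass}
E[(\Phi_{s,t})_*\psi]=E\psi.
\end{equation}
Indeed, the expected mass sent from $[j,j+1)$ to $[0,1)$ equals that sent from $[0,1)$ to $[-j,1-j)$, and we sum over $j\in\Z$.

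Let $\rho_t=(\Phi_{0,t})_*1$. Applying \eqref{mass} to $\psi\circ\Phi_{0,t}$ gives $E[\rho_t\psi]=E\psi(X_t)$. In particular,
$$E\rho_t=1,\qquad E[\rho_t\log\rho_t]=-ES_t.$$
For $u\le t$, let $\rho^u_t(y)$ be a stationary version of $E[\rho_t(y)\mid\G_u]$. If $u\le s\le t$, then $\Phi_{s,t}$ is $\G_u$-measurable, so $\rho^u_t=(\Phi_{s,t})_*\rho^u_s$ almost everywhere. By \eqref{mass},
\begin{equation}\label{l1}
E|\rho^u_t-\rho^s_t|=E|\rho^u_s-\rho^s_s|.
\end{equation}

Take $\epsilon<\beta/5$ small, $L=N^{5\epsilon}$, $m=\lfloor N/L\rfloor$ and $T_k=kL$. The variables $\rho^{T_k}_N(0)$ are probability densities with respect to $P$. The first is $\rho_N(0)$, and each of the others is a conditional expectation of the preceding one. The chain rule for relative entropy, Pinsker's inequality and \eqref{l1} give
\begin{equation}\label{chain}
-ES_N\ge\sum_{k<m}E\Big[\rho^{T_k}_N\log\frac{\rho^{T_k}_N}{\rho^{T_{k+1}}_N}\Big]\ge\frac12\sum_{k<m}\Big(E\big|\rho^{T_k}_{T_{k+1}}-\rho^{T_{k+1}}_{T_{k+1}}\big|\Big)^2.
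\end{equation}

Fix $u=T_k$ and $s=T_{k+1}$. We show that $\rho^u_s$ is concentrated on a sparse set which carries little of $\rho^s_s$. Let $\Psi=\Phi_{u+g,s-g}$ and
$$G(y)=\mathbf 1\big\{\Leb\big(\Psi^{-1}[y-2w,y+2w]\big)\ge100w\big\}.$$
This field is stationary and $\G_u$-measurable, so $E[\rho^u_sG]=EG(X_s)$. The interval $Z_k+[-50w,50w]$ contains $X_{u+g}$ w.o.p. Since $w/\sqrt L\to0$, Lemmas \ref{fresh} and \ref{micro} show that its image under $\Psi$ is shorter than one with probability $1-o(1)$. That image contains $X_{s-g}$, which is within $w$ of $X_s$. Therefore
$$E[\rho^u_sG]=1-o(1).$$

In the other direction, let
$$E'=\big\{\Leb\big(\Psi^{-1}[-3w,3w]\big)\ge100w\big\},\qquad M=\Leb\big(\Phi_{0,s}^{-1}[0,1]\big)=\int_0^1\rho_s(y)\,dy.$$
For $y\in[0,1]$ we have $G(y)\le\mathbf 1_{E'}$. Averaging over these $y$,
$$E[\rho^s_sG]\le E\big[\mathbf 1_{E'}E(M\mid\G_s)\big]=E\big[P(E'\mid\G_s)\,M\big].$$
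W.o.p.\ the event $E'$ is determined by the field in $[u+g,s-g]\times[-N^2,N^2]$. By (A2), $E|P(E'\mid\G_s)-P(E')|$ is negligible. Also $EM=1$, $\|M\|_2=O(N^3)$, and $P(E')\le6/100$ by Markov's inequality. Thus $E[\rho^s_sG]\le6/100+o(1)$.

It follows that $E|\rho^u_s-\rho^s_s|\ge1/2$ for large $N$, uniformly in $k$. By \eqref{chain}, $-ES_N\ge m/8\ge N^{1-\beta}$.
\end{proof}

\begin{proposition}\label{lyap}
There is $\lambda<0$ such that, for all $\beta\in(0,1)$ and $\zeta>0$, w.o.p.
$$|S_t-S_s-\lambda(t-s)|\le\zeta(t-s)\qquad\text{whenever }0\le s\le t\le N,\ t-s\ge N^\beta.$$
\end{proposition}

\begin{proof}
Consider blocks with $L\ge N^{\beta/3}$. Property (T1) holds for $F=S$ with
$$\Omega=w+\sup_{|x|\le w}|\log\Phi'_{0,L-g}(x)-S_{L-g}|.$$
Take $\epsilon$ small in terms of $\beta$ and $\delta_0$. Then $\Omega\prec L$ and $S_{L-g}\prec L$, and \eqref{dist} gives $E\Omega\le CL^{1-\delta_0/2}$.

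First let $m$ be fixed, $T_0=0$ and $L=N/m$. Taking expectations in (T1) gives
$$|ES_N-mES_{N/m}|\le C_mN^{1-\delta_0/2}.$$
By Lemma \ref{additive}, $ES_t=\lambda t+O(t^{1-\delta_0/2})$ for some $\lambda$. Lemma \ref{entropy} gives $ES_t\le-t^{1-\delta_0/4}$ for large $t$, so $\lambda<0$.

Now let $s<t$ be integers in $[0,N]$ with $t-s\ge N^\beta/2$. Choose $T_0=s$, $m=\lfloor\sqrt{t-s}\rfloor$ and $L=(t-s)/m$. By (T1) and \eqref{sum},
$$S_t-S_s-\lambda(t-s)\prec\sqrt m\,L+mL^{1-\delta_0/2}.$$
The right side is smaller than $t-s$ by a power of $N$. A union bound over $s,t$, and the bound $K\prec1$ between integer times, finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sync}]
The almost sure convergence follows from Proposition \ref{lyap} and the Borel--Cantelli lemma. For the estimate, we may assume that $t$ is large, $r\le\sqrt t$ and $\zeta<\delta_0/2$.

Let $N=2^jt$ with $j\ge1$. We use Proposition \ref{lyap}, \eqref{dist}, the bound $K\prec1$ and Markov's inequality. Outside an event of probability $CN^\zeta(rN^{-1/2}+N^{-\delta_0})$, they give
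$$2KI^r_N\le|\lambda|N/16\qquad\text{and}\qquad S_s\le\lambda s/2\quad\text{for all }s\in[N/2,N].$$
For these $s$, integrating $\Phi'_{0,s}$ over $[0,r]$ yields $D^r_s\le re^{3\lambda s/8}\le e^{\lambda s/4}$. Summing the exceptional probabilities over $j$ proves the theorem with $\delta=\delta_0/2$.
\end{proof}

\section{Convergence of the finite-dimensional distributions}\label{s:fdd}

We first study the height collected along one characteristic. After that we treat several characteristics together.

\subsection{Part I: One characteristic}

Heights are not monotone in the starting point, so the left and right paths do not bound them. A supremum over all starting points between these paths would be too large, because it includes exceptional trajectories along which the flow expands. Proposition \ref{lyap} says that our characteristic is not one of those. This allows us to replace it by a trajectory from a deterministic grid of polynomial size.

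\begin{lemma}\label{height}
The process $A$ is tame.
\end{lemma}

\begin{proof}
Let $\Lambda=N^{-1}\Z^2\cap([0,g]\times[-w,w])$. For $z=(s,x)\in\Lambda$, put
$$A^z=\int_s^{L-g}U(t,\Phi_{s,t}(x))\,dt,\qquad\Omega=w+\max_{z\in\Lambda}|A^z-A_{L-g}|.$$

(T1). Fix $k$, and put $u=T_k+g$ and $f(s)=S_s-\lambda s/2$. Let $s^*$ be the first maximizer of $f$ on $(u+N^{-1}\Z)\cap[u,T_{k+1}]$. By Proposition \ref{lyap} with $\beta=\epsilon$, w.o.p.\ $f(s)\le f(u)$ for $u+g\le s\le T_{k+1}$. Hence $s^*\le u+g$. Since $|f'|\le K+|\lambda|$, we also have
$$S_s-S_{s^*}\le1+\lambda(s-s^*)/2\qquad\text{for all }s\in[s^*,T_{k+1}].$$

Choose $x^*\in N^{-1}\Z$ within $1/N$ of $X_{s^*}$. Then $z=(s^*-u,\,x^*-Z_k)$ belongs to $\Lambda$. The distance $\Delta_s=|\Phi_{s^*,s}(x^*)-X_s|$ satisfies
$$\Delta_s'\le\big(\partial_xV(s,X_s)+K\Delta_s\big)\Delta_s.$$
As long as $K\int_{s^*}^s\Delta\le1$, this implies $\Delta_s\le e^2N^{-1}e^{\lambda(s-s^*)/2}$, and hence
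$$K\int_{s^*}^s\Delta\le\frac{2e^2K}{|\lambda|N}<1.$$
By continuity, this bound holds up to time $T_{k+1}$. So the integrals of $U$ along the two trajectories over $[s^*,T_{k+1}]$ differ by at most one. The interval $[T_k,s^*]$ contributes at most $2gK\le w/2$ to $A$. Therefore $|A_{T_{k+1}}-A_{T_k}-(A^z)_k|\le w$, which gives (T1).

(T2). The variable $A^z$ has the law of $A_{L-g-s}$, and $|EA^z-EA_{L-g}|\le Cw$. A union bound over the polynomially many points of $\Lambda$ gives (T2).

(T3). W.o.p.\ all trajectories from $\Lambda$ lie between those from $(0,-2w)$ and $(0,2w)$. Hence $\Omega\le2w+2KI$, where $I$ has the law of $I^{4w}_L$. Apply Theorem \ref{sync} with $t=N^{1/9}$ and $\zeta=1/4$. It gives $I\le N^{1/9}+C$ outside an event of probability $C(wN^{-1/36}+N^{-\delta/9})$. Since $w=N^{1/50}$ and $K\le N^{1/100}$ w.o.p., (T3) follows.
\end{proof}

By Lemma \ref{tame}, there are $a\in\R$, a covariance matrix $\Sigma$ with $\Sigma_{11}=\sigma^2$, and $c\in(0,1/4]$ such that the vector $\Gamma_t=(X_t,A_t-at)$ satisfies
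\begin{equation}\label{moments}
E\Gamma_t=O(t^{1/2-c}),\qquad\Cov\Gamma_t=t\Sigma+O(t^{1-c}),\qquad\Gamma_t\prec\sqrt t.
\end{equation}
We take $c$ small enough that $\|\Omega\|_2\le CN^{1/2-c}$ for both $X$ and $A$.

\subsection{Part II: Several characteristics}

Let $(t_i,x_i)_{i\le q}$ and $T$ be as in Section \ref{s:bc}, and put $N=n^2T$. Let $X^i$ be the characteristic started from $nx_i$ at time $s_i=n^2(T-t_i)$, and set
$$\Gamma^i_t=\Big(X^i_t,\ \int_{s_i}^t\big(U(s,X^i_s)-a\big)\,ds\Big).$$

\begin{proposition}\label{fdd}
As $n\to\infty$, $(n^{-1}\Gamma^i_N)_{i\le q}$ converges in distribution to the value $(B^i_T,W^i_T)_{i\le q}$ of the $\Sigma$-coalescing system.
\end{proposition}

\begin{proof}
Put
$$\kappa=c/2,\qquad m=\lfloor N^\kappa\rfloor,\qquad L=N/m,\qquad T_k=kL,\qquad b=N^{1/2-\kappa/3}.$$
By \eqref{width}, $Y=\Gamma_{L-g}$ is a block variable of width $b$. Let $k_i=\lceil s_i/L\rceil$. For $k\ge k_i$, write $Z^i_k=\lfloor X^i_{T_k}\rfloor$ and $Y^i_k=Y[T_k+g,Z^i_k]$.

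\smallskip
\noindent\emph{Step 1: each path separately.} The increment of $\Gamma^i$ on $[s_i,T_{k_i}]$ has $L^2$ norm $O(\sqrt L)$. By (T1), the errors in the later blocks have total expectation at most $Cm(N^{1/2-c}+g)=o(n)$. Thus
\begin{equation}\label{approx}
\frac1n\max_{k_i\le k\le m}\Big|\Gamma^i_{T_k}-(nx_i,0)-\sum_{k_i\le j<k}Y^i_j\Big|\to0\quad\text{in probability}.
\end{equation}
By \eqref{moments},
$$mEY=o(n),\qquad m\Cov Y=N\Sigma+o(N),\qquad mE|Y|^3=o(n^3).$$
The invariance principle for triangular arrays shows that a random walk with steps distributed as $Y$ rescales to Brownian motion with covariance $\Sigma$. Let $\Gamma^{i,n}$ interpolate linearly between the values $n^{-1}\Gamma^i_{T_k}$ at the times $T_k/n^2$. By \eqref{approx}, each $\Gamma^{i,n}$ converges to such a Brownian motion. In particular, these paths are tight for the uniform topology.

\smallskip
\noindent\emph{Step 2: independence at large distance.} Declare path $i$ free at time $T_{k_i}$. At each time $T_k$, $k<m$, go through the free paths in increasing order of index. If $|Z^i_k-Z^j_k|\le b$ for some $j<i$ that is still free, declare $i$ absorbed by the smallest such $j$. The paths that remain free are more than $b$ apart, and their set is $\F_{T_k}$-measurable.

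Define an auxiliary walk for each $i$, started from $(nx_i,0)$ at step $k_i$. Its $k$-th step is $Y^i_k$ if $i$ remains free at $T_k$, and a new independent copy of $Y$ otherwise. By Lemma \ref{fresh}, these $q$ walks can be coupled w.o.p.\ with independent walks. So they rescale to independent Brownian motions. By \eqref{approx}, each of them stays within $o(n)$ of $\Gamma^i$ at the times $T_k$, up to the absorption of $i$.

We claim that the rescaled absorption times, and the absorbing indices, converge jointly with the walks to those of Section \ref{s:bc}. By Skorohod's representation, we may suppose that the walks and the errors in \eqref{approx} converge almost surely. Free paths whose limits are apart have distance of order $n\gg b$, so neither absorbs the other. When the first coordinates of two limits meet, they cross immediately. Characteristics cannot cross, so one of the two paths is absorbed within time $o(N)$ of this meeting. Almost surely no other meeting or start occurs at that time, and it differs from $T$. Hence it is the larger index of the pair that is absorbed by the smaller. Induction over the at most $q-1$ meetings proves the claim.

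\smallskip
\noindent\emph{Step 3: after absorption.} Suppose that $i$ is absorbed by $j$ at time $T_k$. This event is in $\F_{T_k}$, and on it $|X^i_{T_k}-X^j_{T_k}|\le b+1$. Let $\ell=N^{1-\kappa/2}$. For small $\zeta$ we have $(b+1+2w)\ell^{\zeta-1/2}\to0$. Apply \eqref{restart} and Theorem \ref{sync}, and sum over $k,i,j$. With probability tending to one, every absorption satisfies
$$|X^i_{T_k+g+s}-X^j_{T_k+g+s}|\le e^{\lambda s/4}\qquad\text{for all }s\in[\ell,N].$$
Since $|\partial_xU|\le K$, the increments of $\Gamma^i$ and $\Gamma^j$ after time $T_k+g+\ell$ then differ by $o(1)$.

The remaining period, rounded up to whole blocks, has length at most $g+\ell+L=o(N)$. By the tightness in Step 1, the oscillations of $\Gamma^{i,n}$ and $\Gamma^{j,n}$ over it tend to zero in probability. So, in the limit, both coordinates of path $i$ copy the increments of path $j$ from the absorption on. Together with Step 2, this identifies the limit of $(\Gamma^{i,n})_{i\le q}$ as the $\Sigma$-coalescing system.
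\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}

By \eqref{sol} and a time shift by $N$, the vector $(H_n(t_i,x_i))_{i\le q}$ is distributed as the image of $(n^{-1}\Gamma^i_N)_{i\le q}$ under the map $(y,z)\mapsto h_0(y)+z$. The function $h_0$ has countably many discontinuities, and each $B^i_T$ has a density. Proposition \ref{fdd} and Lemma \ref{tilt} therefore give the convergence of finite-dimensional distributions, with
$$\theta=\Sigma_{12}/\sigma^2,\qquad\tau^2=\Sigma_{22}-\theta^2\sigma^2.$$

Suppose now that $h_0$ is bounded, and let $H$ be the limit of $H_n$. By \eqref{moments}, $EH_n(z)^2$ is bounded, uniformly in $n$ and in $z$ in a compact set. Hence $E|H_n(z)-H_n(z')|\to E|H(z)-H(z')|$. At positive times the right side tends to zero as $z'\to z$, because Brownian paths from nearby points coalesce quickly. Divide a rectangle into small cells, and replace $H_n$ in each cell by its value at the center. By bounded convergence, the expected $L^1$ error tends to zero when first $n\to\infty$ and then the mesh tends to zero. The same holds for $H$, so the convergence extends to $L^1_{\rm loc}$.

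Finally, if $\eta$ and $\mu$ are independent, then $E[A_t\mid\eta]=tE\mu(0,0)$. Thus $a=E\mu(0,0)$ and $\Cov(X_t,A_t)=0$, which gives $\theta=0$.\hfill$\square$

\appendix

\section{Proofs of the auxiliary results of Section \ref{s:model}}\label{a:aux}

\begin{proof}[Proof of Lemma \ref{fresh}]
At negligible cost, we may suppose that $Y$ is a function of the field in $[0,\ell]\times[-b/3,b/3]$ and that $|Y|\le N^4$. Then $Y$ takes polynomially many values. Fix such values $y^i$, and integers $|z^i|\le N^2$ that are more than $b$ apart. Let $E_i=\{Y[t+g,z^i]=y^i\}$.

The event $\bigcap_iE_i$ depends on a set of diameter $O(N^2)$ at distance $g$ from the half-plane of times $\le t$. By (A2),
$$E\Big|P\Big(\bigcap_iE_i\,\Big|\,\F_t\Big)-P\Big(\bigcap_iE_i\Big)\Big|$$
is negligible. The rectangles carrying the $E_i$ are separated by vertical strips of width at least $b/3\ge g$. After $q-1$ further applications of (A2), we see that $P(\bigcap_iE_i)-\prod_iP(E_i)$ is negligible too. It remains to sum over the polynomially many choices of $(y^i)$ and $(z^i)$.
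\end{proof}

\begin{lemma}\label{additive}
Let $f$ be continuous on $[1,\infty)$, and let $0\le\beta<1$. Suppose that $|f(mt)-mf(t)|\le C_mt^\beta$ for all integers $m\ge1$ and all $t\ge1$. Then $f(t)=\alpha t+O(t^\beta)$ for some constant $\alpha$.
\end{lemma}

\begin{proof}
The case $m=2$ shows that $\alpha(t)=\lim_jf(2^jt)/(2^jt)$ exists and that $|f(t)-\alpha(t)t|\le Ct^\beta$. The general case gives $\alpha(mt)=\alpha(t)$, so $\alpha$ is constant on the rationals. The bound extends to all $t$ by continuity of $f$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tame}]
We may assume that $\delta\le1/4$ in (T3), with the same $\delta$ for $F$ and $F'$. Let $\gamma$ be the least number in $[1/2,1]$ such that $F_t-EF_t\prec t^\gamma$. It exists because $F_t\prec t$, and because $\prec$ allows an arbitrarily small power. By (T2) and (T3),
\begin{equation}\label{omega}
\|\Omega\|_2\prec N^{1/8}+N^{-\delta/2}L^\gamma\le2N^{\gamma-\delta/2}.
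\end{equation}
Take $T_0=0$, $m=\lfloor N^{\delta/4}\rfloor$ and $L=N/m$. Sum (T1) over $k$, and apply \eqref{sum} to $F_{L-g}$ and to $\Omega$. We obtain
$$F_N-mEF_{L-g}\prec\sqrt m\,L^\gamma+mE\Omega\prec N^\gamma m^{1/2-\gamma}+N^{\gamma-\delta/4}.$$
The same bound follows for $F_N-EF_N$. If $\gamma>1/2$, this contradicts the minimality of $\gamma$. So $\gamma=1/2$, and \eqref{omega} gives $\|\Omega\|_2\le CN^{1/2-\delta/3}$.

Now keep $m$ fixed, with $L=N/m$. By (T1), the vector $(F_N,F'_N)$ is within $C_mN^{1/2-\delta/3}$ in $L^2$ of a sum of $m$ independent copies of $(F_{L-g},F'_{L-g})$. Moreover $\|F_L-F_{L-g}\|_2\le Cw$ and $\|F_N-EF_N\|_2\prec\sqrt N$, and likewise for $F'$. Hence
\begin{align*}
|EF_N-mEF_L|&\le C_mN^{1/2-\delta/4},\\
|\Cov(F_N,F'_N)-m\Cov(F_L,F'_L)|&\le C_mN^{1-\delta/4}.
\end{align*}
Lemma \ref{additive} completes the proof, with $c=\delta/4$.
\end{proof}

\section{On the condition $\sigma>0$}\label{a:sigma}

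We prove Proposition \ref{examples} through a criterion that applies to other fields as well.

\begin{lemma}\label{criterion}
Suppose that $V$ has a finite range of dependence $r_0$, and that its supremum norm on the unit square has all exponential moments. Suppose also that there are $c_1<c_2$ and $C$ such that, for every $\ell\ge1$, each of the events
$$\{V(t,c_1t)<c_1\text{ for all }t\in[0,\ell]\},\qquad\{V(t,c_2t)>c_2\text{ for all }t\in[0,\ell]\}$$
has probability at least $e^{-C\ell}$. Then $\sigma>0$.
\end{lemma}

\begin{proof}
In this proof $\F_t$ is generated by $V$ alone. Fix $\zeta>0$ and put $B=\zeta\log N$. The exponential moments imply that w.o.p.\ $r_0|V|\le B$ on $[-N^3,N^3]^2$.

Let $M_t=E[X_N\mid\F_t]$. For $t\le N-r_0$, w.o.p.\ $X_N$ lies between the two points $\Phi_{t+r_0,N}(X_t\pm B)$. The map $\Phi_{t+r_0,N}$ is independent of $\F_t$, so w.o.p.
\begin{equation}\label{mart}
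|M_t-X_t-EX_{N-t-r_0}|\le B+1.
\end{equation}

Let $\ell=(4B+3)/(c_2-c_1)$ and $t'=t+r_0+\ell\le N-r_0$. Translate the first event in the hypothesis to $(t+r_0,X_t+B)$, and the second to $(t+r_0,X_t-B)$. Given $\F_t$, each has probability at least $e^{-C\ell}$. The corresponding segment is a barrier for $X$. So, up to negligible events, they imply respectively
$$X_{t'}\le X_t+B+c_1\ell\qquad\text{and}\qquad X_{t'}\ge X_t-B+c_2\ell.$$
By \eqref{mart} at time $t'$, they place $M_{t'}$ in two $\F_t$-measurable half-lines at distance one from each other. One of these is at distance at least $1/2$ from $M_t$. Hence
$$E(M_{t'}-M_t)^2\ge\tfrac14e^{-C\ell}-\text{negligible}.$$
Summing over disjoint time intervals gives $\Var X_N\ge N^{1-C'\zeta}$ for large $N$, with $C'$ independent of $\zeta$. For small $\zeta$, Proposition \ref{const} then forces $\sigma>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{examples}]
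Both fields have finite range and all exponential moments. We check the remaining hypothesis of Lemma \ref{criterion} with $c_1=1$ and $c_2=2$.

In the Poisson case, the first event occurs when a neighborhood of the segment, of area $O(\ell)$, contains no points. The second occurs when each of $O(\ell)$ suitable disjoint cells of fixed size contains a large enough fixed number of points.

In the Gaussian case, we use that symmetric convex sets are positively correlated under a centered Gaussian measure \cite{ro}. Cutting the segment into unit pieces shows that $|V|\le1$ on the whole segment with probability at least $e^{-C\ell}$. Since $\int\varphi\ne0$, adding a constant to $\xi$ on a set of area $O(\ell)$ shifts $V$ on the segment by any prescribed constant. By the Cameron--Martin formula and Jensen's inequality, a shift of $\xi$ by $f$ leaves a symmetric event with at least $e^{-\|f\|_2^2/2}$ times its probability. Here $\|f\|_2^2=O(\ell)$, so both events have the required probability.

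Finally, let $\mu$ be as in the statement, and let $Q\ge0$ be the covariance function of $U$. It is continuous, and $Q(0,0)>0$. By independence,
$$\Var A_N=E\int_0^N\!\!\int_0^NQ(s-s',X_s-X_{s'})\,ds\,ds'.$$
W.o.p.\ the integrand is at least $Q(0,0)/2$ whenever $|s-s'|\le c'/K$, for a constant $c'>0$. Hence $\Var A_N\ge N^{1-\zeta}$ for every $\zeta>0$ and large $N$. By \eqref{moments}, $\Sigma_{22}>0$. Since $\theta=0$, we conclude that $\tau^2=\Sigma_{22}>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ba} P.~H. Baxendale, Lyapunov exponents and relative entropy for a stochastic flow of diffeomorphisms, \emph{Probab. Theory Related Fields} 81 (1989).

\bibitem{bht} O. Blondel, M.~R. Hil\'ario and A. Teixeira, Random walks on dynamical random environments with nonuniform mixing, \emph{Ann. Probab.} 48 (2020).

\bibitem{ch} G. Cannizzaro and M. Hairer, The Brownian Castle, \emph{Comm. Pure Appl. Math.} 76 (2023); arXiv:2010.02766.

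\bibitem{clpz} G. Chen, X. Li, E.~B. Procaccia and Y. Zong, A Brownian web invariance principle: localized disturbance flows and Hastings--Levitov(0), arXiv:2611.22175.

\bibitem{cfd} C.~F. Coletti, L.~R.~G. Fontes and E.~S. Dias, Scaling limit for a drainage network model, \emph{J. Appl. Probab.} 46 (2009).

\bibitem{cv} C. Coletti and G. Valle, Convergence to the Brownian Web for a generalization of the drainage network model, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 50 (2014).

\bibitem{cr} H. Crauel, Extremal exponents of random dynamical systems do not vanish, \emph{J. Dynam. Differential Equations} 2 (1990).

\bibitem{kk} T. Komorowski and G. Krupa, On stationarity of Lagrangian observations of passive tracer velocity in a compressible environment, \emph{Ann. Appl. Probab.} 14 (2004).

\bibitem{kp} T. Komorowski and G. Papanicolaou, Motion in a Gaussian incompressible flow, \emph{Ann. Appl. Probab.} 7 (1997).

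\bibitem{le} F. Ledrappier, Positivity of the exponent for stationary sequences of matrices, in \emph{Lyapunov Exponents}, Lecture Notes in Math. 1186, Springer, 1986.

\bibitem{ma} D. Malicet, Random walks on $\mathrm{Homeo}(S^1)$, \emph{Comm. Math. Phys.} 356 (2017).

\bibitem{nt} J. Norris and A. Turner, Weak convergence of the localized disturbance flow to the coalescing Brownian flow, \emph{Ann. Probab.} 43 (2015).

\bibitem{pi} V.~V. Piterbarg, Expansions and contractions of isotropic stochastic flows of homeomorphisms, \emph{Ann. Probab.} 26 (1998).

\bibitem{pl} V.~A. Pliss, On a conjecture of Smale, \emph{Differ. Uravn.} 8 (1972).

\bibitem{rs} K. Ravishankar and K. Saha, Convergence of a drainage network model with branching to the Brownian net, arXiv:2610.40555.

\bibitem{ro} T. Royen, A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions, \emph{Far East J. Theor. Stat.} 48 (2014).

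\bibitem{svz} R. Santos, G. Valle and L. Zuazn\'abar, On the convergence of the drainage network with branching, arXiv:2206.04235.

\bibitem{ss} R. Sun and J.~M. Swart, The Brownian net, \emph{Ann. Probab.} 36 (2008).

\end{thebibliography}

\end{document}
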